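\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\AV}{\operatorname{AV}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\unip}{\mathrm{Unip}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sm}{\mathsf{m}}

\title{Unipotent Representations and Real Points of Nilpotent Covers}
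\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the associated cycle of every unipotent Arthur packet of a real reductive group: it is the cycle of real points on a finite cover of a nilpotent orbit. This extends, from the principal orbit to all special orbits, the description of special unipotent representations by a dual group parameter and a component of the associated variety. We also show that the coefficients of the stable character of a unipotent packet all have the same sign.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected reductive group $\bG$. The special unipotent representations of $G$, predicted by Arthur and defined in \cite{BV,ABV}, come in finite families indexed by special nilpotent orbits. Mason-Brown \cite{MB} classified the family of the principal orbit. He showed that it consists of all irreducible representations of infinitesimal character $0$, and he computed their Langlands parameters and associated varieties. These two invariants together determine the representation. Indeed, each L-packet of infinitesimal character $0$ has exactly one member whose associated variety contains a given principal $\bK$-orbit (compare \cite{Sh}).

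For other orbits, the following is now known.
\begin{enumerate}
\item Complex groups are treated in \cite{BV,LMBM,MMY}.
\item For real classical groups, Barbasch, Ma, Sun, and Zhu \cite{BMSZ} constructed the representations by theta lifting and computed their associated cycles. For exceptional groups there are computer calculations of Adams, van Leeuwen, Miller, and Vogan, which do not give associated cycles (see \cite{Yu}).
\item Yu \cite{Yu} gave a uniform classification by associated cycles when the dual orbit is quasi-distinguished.
\end{enumerate}
Outside the range of (3), associated varieties can be reducible, and different representations can have the same associated cycle. Both happen for the principal orbit. In this paper we determine how Arthur parameters and associated varieties fit together, for every group and every orbit.

\subsection{Special unipotent representations}

Let $\theta$ be a Cartan involution, with fixed group $\bK\subset\bG$ and $-1$-eigenspace $\fp\subset\fg$. Fix a nilpotent orbit $\cO^\vee\subset\fg^\vee$ and an $\mathfrak{sl}(2)$-triple $(e^\vee,f^\vee,h^\vee)$ for it. Let $I\subset U(\fg)$ be the maximal ideal of infinitesimal character $\lambda=h^\vee/2$. Its associated variety is the closure of the special orbit $\cO=d(\cO^\vee)$, and every special orbit arises in this way. Write $\unip(\cO^\vee)$ for the set of irreducible $(\fg,\bK)$-modules killed by $I$.

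Let $\Xi$ be the set of $\bK$-orbits on $\cO\cap\fp$. For $\xi\in\Xi$, let $m_\xi(\pi)$ be the multiplicity of $\xi$ in the associated cycle of $\pi$. It is the dimension of the isotropy representation $\chi_\xi(\pi)$ of $\bK_\xi$, the reductive part of the stabilizer of a point $e\in\xi$ \cite{V91}.

Let $\Psi$ be the set of conjugacy classes of Arthur parameters $\psi:W_{\mathbb R}\times SL_2(\CC)\to\bG^L$ which are trivial on $\CC^\times$ and have nilpotent orbit $\cO^\vee$. We assume $\Psi\neq\emptyset$. Each $\psi$ has a stable virtual character
$$\eta_\psi=\sum_\pi(-1)^{\ell(\pi)-\ell(\psi)}m_\psi(\pi)\,\pi,\qquad m_\psi(\pi)\in\mathbb Z_{\geq0},$$
whose definition is recalled in Section \ref{sec:packets}. Its support is the Arthur packet $\Pi_\psi$. Put
$$\Pi_{\psi,\xi}=\{\pi\in\Pi_\psi\mid \xi\subset\AV(\pi)\}.$$
By \cite[Cor 27.13]{ABV}, $\unip(\cO^\vee)$ is the union of the sets $\Pi_{\psi,\xi}$.

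Finally, let $\widetilde\cO\to\cO$ be the finite cover attached to $\cO^\vee$ by refined Barbasch-Vogan duality. We use the maximal representative, denoted $D(\cO^\vee,1)$ in \cite{MMY}.

\subsection{Main results}

\begin{theorem}\label{thm:A}
Let $G$, $\cO^\vee$, and $\psi\in\Psi$ be arbitrary.
\begin{itemize}
\item[(i)] The parity of $\ell(\pi)$ is constant on $\Pi_\psi$. Thus $\eta_\psi=\pm\sum m_\psi(\pi)\pi$.
\item[(ii)] There is a lift $g_\psi$ of $-\theta$ to $\widetilde\cO$ such that for all $\xi=\bK e\in\Xi$
$$\sum_{\pi\in\Pi_\psi}m_\psi(\pi)m_\xi(\pi)=\#\{\tilde e\in\widetilde\cO\mid \tilde e\mapsto e,\ g_\psi\tilde e=\tilde e\}.$$
\end{itemize}
\end{theorem}

Under the Kostant-Sekiguchi correspondence, the fixed points in (ii) become real points (Section \ref{sec:real}). The next statement is immediate. It applies, for instance, to all orbits in type $A$. The principal case is $\cO^\vee=\{0\}$.

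\begin{corollary}\label{cor:B}
Suppose $\widetilde\cO=\cO$. Then every $\Pi_{\psi,\xi}$ has exactly one element $\pi(\psi,\xi)$, and this element has $m_\psi=m_\xi=1$. The map $\Psi\times\Xi\to\unip(\cO^\vee)$ so defined is surjective.
\end{corollary}

If $\cO^\vee$ is even, we can say more. Then $\widetilde\cO$ is Galois, and its group is Lusztig's quotient $\Gamma=\bar A(\cO)$. Let $\widehat\bG=\bG_{\mathrm{ad}}\rtimes\{1,\tau\}$, where $\tau$ acts on $\bG_{\mathrm{ad}}$ by $\theta$ and on $\cO$ by $-\theta$. This group and its action depend only on the inner class of $G$. The component group of a stabilizer in $\widehat\bG$ has a quotient $\widehat\Gamma=\Gamma\sqcup\Gamma^-$. Since $\tau$ fixes $e$, each $\xi$ gives a $\Gamma$-conjugacy class of involutions $\bar\xi\in\Gamma^-$. The lifts of $-\theta$ to $\widetilde\cO$ are indexed by $g\in\Gamma^-$, and $g$ has $\#\{\gamma\in\Gamma\mid\gamma g\gamma^{-1}=\bar\xi\}$ fixed points above $e$.

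Dually, put $\Gamma^\vee=\bar A(\cO^\vee)$. The involution $\theta^\vee=\mathrm{Ad}(\psi(j)e^{\pi i\lambda})$ negates $e^\vee$, so it gives a class $\bar\psi\in\Gamma^{\vee-}$. Let $I_\xi\subset Z_\Gamma(\bar\xi)$ be the image of $\bK_\xi$, and let $I_\psi\subset Z_{\Gamma^\vee}(\bar\psi)$ be the image of the centralizer of $\psi$. Call $\xi$ or $\psi$ \emph{full} if the corresponding inclusion is an equality.

\begin{theorem}\label{thm:C}
Let $\cO^\vee$ be even. There is a bijection between the conjugacy classes in $\Gamma^-$ and in $\Gamma^{\vee-}$, which depends only on $\cO^\vee$ and the inner class and preserves orders of centralizers, with the following properties.
\begin{itemize}
\item[(i)] $\Pi_{\psi,\xi}\neq\emptyset$ if and only if $\bar\xi$ corresponds to $\bar\psi$. In that case
$$\sum_\pi m_\psi(\pi)m_\xi(\pi)=|Z_\Gamma(\bar\xi)|.$$
\item[(ii)] Suppose also that $\xi$ and $\psi$ are full. Then there is a $\bK_\xi$-invariant character $\omega$ of $\ker(\bK_\xi\to\Gamma)$ such that $\chi_\xi$ is a bijection
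$$\Pi_{\psi,\xi}\xrightarrow{\sim}\{\text{irreducible representations of }\bK_\xi\text{ lying over }\omega\},$$
and $m_\psi(\pi)=\dim\chi_\xi(\pi)$.
\end{itemize}
\end{theorem}

All $\xi$ and $\psi$ are full for $Sp(2n,\mathbb R)$ and $SO(p,q)$, and for the orbits $G_2(a_1)$, $F_4(a_3)$, and $E_8(a_7)$. For example, the three packets of $E_8(a_7)$ are indexed by the irreducible representations of $S_5$, of $S_2\times S_3$, and of the dihedral group of order $8$.

These results fall short of a bijective parameterization of $\unip(\cO^\vee)$ in two respects. We do not decide when two different sets $\Pi_{\psi,\xi}$ overlap; for the principal orbit this can be read from \cite{MB}. Also, outside Corollary \ref{cor:B} and Theorem \ref{thm:C}(ii), we obtain the weighted size of $\Pi_{\psi,\xi}$ but not a list of its members.

The proof compares $\eta_\psi$ with twisted characters of the complex group, in the spirit of base change \cite{Cl}. The comparison uses the involution module of Lusztig and Vogan \cite{LV,Lu}. Earlier, Kottwitz \cite{Ko}, following Assem, related stable nilpotent orbital integrals to Lusztig's quotient, and Barbasch and Trapa \cite{BT} studied stable combinations of special unipotent representations. Cancellation in $\eta_\psi$ is excluded by an induction which alternates between $\bG$ and $\bG^\vee$. This step uses tables of nilpotent orbits, and \cite{Yu} for its base cases.

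\section{Preliminaries}

\subsection{Associated cycles}\label{sec:AC}

A virtual Harish-Chandra module or bimodule is \emph{$\cO$-bounded} if its constituents have associated varieties in $\overline\cO$. It is \emph{small} if they have associated varieties in $\overline\cO\setminus\cO$. No nonzero module killed by $I$ is small.

Let $\mathcal F$ be the space of $\bK$-invariant constructible functions on the flag variety $\cB$. An equivariant perverse sheaf or $\mathcal D$-module $F$ has a stalk Euler characteristic $\eu(F)\in\mathcal F$. For $f\in\mathcal F$, let $\AV(f)$ be the moment map image of its characteristic cycle. For $w\in W$, let $R_wf(b)$ be the Euler integral of $f$ over the Borel subalgebras in position $w$ to $b$. Letting a simple reflection $s$ act by $-R_s$ makes $\eu$ equivariant for coherent continuation.

Let $\sigma$ be the special representation attached to $\cO$, and let $\varepsilon\in\CC[W]$ be its central idempotent. By \cite{Ro}, the $W$-action preserves $\AV$, and
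\begin{equation}\label{eq:Rossmann}
\varepsilon\mathcal F=\bigoplus_{\xi\in\Xi}\sigma_\xi,
\end{equation}
where $\sigma_\xi\simeq\sigma$ consists of functions with $\AV(f)\subset\overline\xi$. If $F$ is simple and $\cO$-bounded, the $\sigma_\xi$-component of $\eu(F)$ is identified with the polynomial giving $m_\xi$ on the coherent family of $F$. This polynomial is a multiple of the Goldie rank polynomial of the annihilator \cite{Ch}.

\subsection{Langlands parameters}

Let $\mu$ be a dominant infinitesimal character, and let $y\in\bG^L\setminus\bG^\vee$ satisfy $y^2=e^{2\pi i\mu}$. Let $\bK^\vee\subset\mathbf H^\vee$ be the centralizers of $y$ and $y^2$ in $\bG^\vee$. Let $\cP^\vee$ be the partial flag variety of $\mathbf H^\vee$ defined by $\mu$, and $p:\cB^\vee\to\cP^\vee$ the projection from the full flag variety. A $\bK^\vee$-orbit $S\subset\cP^\vee$ is a Langlands parameter. Let $\St(S)$ be the sum of the standard representations of $G$ with this parameter.

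Fix a strong real form lifting $G$. An irreducible $\pi$ with such a parameter corresponds to a simple perverse sheaf $P(\pi)$ on $\cP^\vee$, equivariant for a cover of $\bK^\vee$. The center of the simply connected cover of the derived group of $\bG^\vee$ acts on these sheaves, where it acts, by a character independent of $\pi$. Let $\ell(\pi)$ be the dimension of the support of $P(\pi)$. By \cite[Thm 1.24]{ABV},
$$f_\pi:=(-1)^{\ell(\pi)}\eu(P(\pi))=\sum_S[\St(S):\pi]\,1_S.$$
So a linear form $\Phi$ on invariant constructible functions defines a virtual representation
$$[\Phi]=\sum_\pi\Phi(f_\pi)\,\pi=\sum_S\Phi(1_S)\St(S).$$
We use two standard features of Vogan duality (\cite{V82}, \cite[Ch 16-17]{ABV}, \cite[Sec 10]{AdC}).
\begin{itemize}
\item[(D1)] Translation to a wall is transpose to $p^*$. Coherent continuation is transpose to the operators $R_w$ on $\cB^\vee$. The operator $C_w=\sum_vP_{v,w}(1)R_v$ takes each $f_\pi$ to a nonnegative combination of such functions from the same block.
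\item[(D2)] Let $\mu$ be regular and integral. The representations belonging to $y$ form a block. If $S$ lies over the twisted involution $ww_0$, then $\St(S)$ consists of one standard module on each $\bK$-orbit in $\cB$ over $w$. The sheaves $P(\pi)$ are the localizations of a block of a real form of $\bG^\vee$, and the relation between the two blocks is symmetric.
\end{itemize}

\subsection{Arthur packets}\label{sec:packets}

For $\psi\in\Psi$, take $\mu=\lambda$ and $y=\psi(j)e^{\pi i\lambda}$. The orbit $S_\psi$ of the base point $p_0\in\cP^\vee$ is closed; let $\ell(\psi)$ be its dimension. Since $e^\vee$ is even in $\mathbf H^\vee$, the moment map of the component of $T^*\cP^\vee$ containing $p_0$ is an isomorphism near $e^\vee$. The only conormal variety of an orbit which passes through $(p_0,e^\vee)$ is that of $S_\psi$. Let $\sm_\psi(f)$ be its coefficient in the characteristic cycle of $f$, normalized by $\sm_\psi(1_{S_\psi})=1$. By definition,
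$$\eta_\psi=[\sm_\psi],\qquad m_\psi(\pi)=|\sm_\psi(f_\pi)|.$$
If $\cO^\vee$ is even, let $\chi_\psi(\pi)$ be the isotropy representation at $e^\vee$ of the global sections of the $\mathcal D$-module $P(\pi)$. Its dimension is $m_\psi(\pi)$.

\begin{lemma}\label{lem:reductions}
\begin{itemize}
\item[(i)] Let $\mathbf M^L$ be the centralizer in $\bG^L$ of a torus of $\bK^\vee$ fixing $p_0$, and let $\cP_M^\vee\subset\cP^\vee$ be its parameter space. If $\mathbf M^L$ is dual to the Levi factor $M$ of a real parabolic of $G$, then
$$f_\pi|_{\cP^\vee_M}=\sum_{\pi'}[\Ind_M^G\pi':\pi]f_{\pi'},$$
and $\eta_\psi=\Ind_M^G\eta_{\psi_M}$ when $\psi$ factors through a parameter $\psi_M$ for $M$. If there is no such $M$, both left sides vanish.
\item[(ii)] Let $G_{sc}$ be the real points of the simply connected cover of the derived group. Each part of Theorem \ref{thm:A} for $G$ follows from the same part for $G_{sc}$.
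\item[(iii)] Assume Theorem \ref{thm:A}(i) for the parameters of $G_{sc}$ with even orbit. Let $\mu$ be regular integral, and let $e^\vee$ be an even nilpotent element negated by $y$. Define $\cP^\vee$ and $\sm$ from $e^\vee$ as above. Then the nonzero numbers $\sm(p_*f_\pi)$ all have the same sign.
\end{itemize}
\end{lemma}

\begin{proof}
The first formula in (i) is induction in stages for standard modules. The second is a case of \cite[Thm 26.25]{ABV}.

The restriction of $\St(S)$ to $G_{sc}$ is the corresponding sum for $G_{sc}$. So the same holds for $\eta_\psi$, and $f_{\pi'}$ pulls back to $\sum_\pi[\pi:\pi']f_\pi$ for each irreducible $\pi'$ of $G_{sc}$. Every $\pi$ in this sum has $\ell(\pi)=\ell(\pi')$, so applying $\sm_\psi$ produces no cancellation. This gives (ii).

In (iii), $p^*p_*$ is one of the operators $C_w$, and it takes $f_\pi$ to a nonnegative combination of functions $f_{\pi_1}$ pulled back from $\cP^\vee$. For these, restrict to $G_{sc}$ as in (ii) and translate to $h^\vee/2$.
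\end{proof}

We call $\psi$ \emph{elliptic} if it factors through no proper $\mathbf M^L$.

\subsection{Nilpotent covers and bimodules}

We need the following results.
\begin{itemize}
\item[(Q1)] If $\cO^\vee$ is the saturation of an orbit of a Levi subgroup $\mathbf M^\vee$, then $\widetilde\cO$ is the open orbit in $\bG\times^{\mathbf P}(\widetilde\cO_M\times\mathfrak n)$, where $\mathbf P=\mathbf{MN}$. If $\cO^\vee$ is even, $U(\fg)/I$ is a filtered quantization of $\CC[\cO]$; in particular it has multiplicity one \cite{LMBM,MMY}.
\item[(Q2)] Let $J$ be a primitive ideal of integral infinitesimal character. Tensor product over $U(\fg)/J$ of Harish-Chandra bimodules with modules or bimodules is exact modulo small objects. If $J$ has multiplicity one, the generic fiber $B\mapsto B_e$ is a monoidal equivalence from Harish-Chandra $U(\fg)/J$-bimodules, modulo small ones, to representations of Lusztig's quotient \cite{Lo11,LO}.
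\item[(Q3)] If $\bG$ is simple and simply connected and $\cO^\vee$ is quasi-distinguished, every nonzero $\chi_\xi(\pi)$ with $\pi\in\unip(\cO^\vee)$ is irreducible (\cite{Yu}; see \cite{BMSZ} for classical groups).
\end{itemize}
In the multiplicity one case of (Q2), $\gr B$ is a vector bundle on the open orbit, so $\chi_\xi(B\otimes X)=B_e\otimes\chi_\xi(X)$. We use (Q3) only for distinguished orbits and for the \emph{triangular} orbits of types $B$, $C$, $D$, which have partitions
$$(2k+1,(2k-1)^2,\dots,1^2),\qquad((2k)^2,\dots,2^2),\qquad((2k-1)^2,\dots,1^2).$$

\subsection{Toral orbits}

Call a nilpotent orbit in a simple Lie algebra \emph{toral} if the centralizer $\mathfrak r$ of its $\mathfrak{sl}(2)$-triple is abelian. This holds whenever an automorphism acts on $\mathfrak r$ by $-1$.

\begin{lemma}\label{lem:toral}
\begin{itemize}
\item[(i)] Outside type $A$, the toral orbits which are not even are $A_4+A_1$ and $D_5(a_1)$ in $E_6$; $A_4+A_1$ in $E_7$; and $D_7(a_2)$ and $E_6(a_1)+A_1$ in $E_8$.
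\item[(ii)] In types $A$ and $E_6$, no inner automorphism fixing the triple acts by $-1$ on a nonzero $\mathfrak r$.
\item[(iii)] If $\cO$ and $d(\cO)$ are both even and toral, then $\cO$ is triangular, or is $G_2(a_1)$, $F_4(a_3)$, $E_8(a_7)$, or $D_4(a_1)\subset E_6$.
\end{itemize}
\end{lemma}

\begin{proof}
For exceptional types, use the tables of \cite[Ch 13]{Ca}. In (ii), the only relevant disconnected centralizer is that of $D_4(a_1)$, where $S_3$ acts on $\mathfrak r$ by its reflection representation.

In type $A$, toral means that the parts are distinct. An even toral partition then has a repeated part in its transpose. In types $B$, $C$, $D$, toral means that the parts are all odd (all even in type $C$), with multiplicities at most two. Such an orbit is even. An orthogonal toral partition with $2k$ or $2k+1$ parts has size at least that of the triangular one. Its dual has largest part at most $2k$ or $2k+1$, so if it is toral it has size at most that of the triangular one. This forces equality.
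\end{proof}

\section{Even Dual Orbits}

In this section $\cO^\vee$ is even, so $\mathbf H^\vee=\bG^\vee$.

\subsection{Cells}

Let $J^\vee$ be the kernel of $U(\fg^\vee)\to\Gamma(\cP^\vee,\mathcal D)$. It has multiplicity one, because the moment map is birational. By (Q2), the simple bimodules for $I$ are indexed by irreducible representations $E$ of $\Gamma$. The simple non-small bimodules for $J^\vee$ are indexed by those of $\Gamma^\vee$. Vogan duality for the complex group, which is $w\mapsto ww_0$, matches these two sets \cite[Sec 5]{BV}. Write $E\mapsto E^\vee$ for this bijection.

\begin{lemma}\label{lem:cells}
Write $\varepsilon\pi=\sum\Omega_{\pi'\pi}\pi'$ for $\pi\in\unip(\cO^\vee)$.
\begin{itemize}
\item[(i)] The same formula holds, modulo small modules, for the corresponding irreducible modules of regular infinitesimal character.
\item[(ii)] $\Omega$ is block diagonal, and its blocks are idempotents of rank one with positive entries. We call the blocks \emph{cells}. The parity of $\ell$ is constant on each cell.
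\item[(iii)] We have
$$\sum_{\pi'}\Omega_{\pi'\pi}\chi_\xi(\pi')=\frac{\CC[\Gamma]}{|\Gamma|}\otimes\chi_\xi(\pi),\qquad
\sum_{\pi'}\Omega_{\pi\pi'}\chi_\psi(\pi')=\frac{\CC[\Gamma^\vee]}{|\Gamma^\vee|}\otimes\chi_\psi(\pi).$$
\item[(iv)] $\dim E=\dim E^\vee$, and $E\mapsto E':=E^\vee\otimes\mathrm{triv}^\vee$ is an isomorphism of representation rings.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z$ be central in $\CC[W]$ and let $J$ be as in (Q2). The element $z$ acts as a combination of projective functors, and its left and right actions on classes of bimodules agree. So the constituents of $z[U(\fg)/J]$ are killed by $J$ on both sides. By (Q2), for any module or bimodule $X$ killed by $J$,
$$z[X]\equiv z[U(\fg)/J]\otimes_{U(\fg)/J}X$$
modulo small objects. Thus $z$ preserves annihilators modulo small objects. Since $z$ commutes with translation, (i) follows.

Take $J=I$. The generic fiber of $z[U(\fg)/I]$ defines a ring homomorphism $z\mapsto V_z\in R(\Gamma)\otimes\CC$. The action of $z$ on the cell of bimodules with left annihilator $I$ factors through it. That cell has as many distinct constituents as $\Gamma$ has conjugacy classes \cite[Prop 5.28]{BV}, so the homomorphism is surjective. Multiplicity polynomials transform by $\sigma$, so $\dim V_z$ is the scalar by which $z$ acts on $\sigma$. Hence $V_\varepsilon$ is the primitive idempotent $\CC[\Gamma]/|\Gamma|$. This proves the first formula of (iii). It also shows that $\Omega$ is a nonnegative idempotent matrix with positive diagonal. Such a matrix has the block form in (ii).

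The same argument applies to $J^\vee$, whose cell is the twist of the previous one by $\mathrm{sgn}$. The special representation of $\cO^\vee$ is $\sigma\otimes\mathrm{sgn}$, since the three exceptional special orbits are not even. By (D1), the nonnegative matrix obtained on the dual side has entries $(-1)^{\ell(\pi)-\ell(\pi')}\Omega_{\pi\pi'}$. This gives the parity assertion and the rest of (iii).

For the complex group, the diagonal entries give $(\dim E)^2/|\Gamma|=(\dim E^\vee)^2/|\Gamma^\vee|$. Taking minima, $|\Gamma|=|\Gamma^\vee|$, so the dimensions agree. The characters of both groups are real, so multiplication matrices are symmetric. Choose $z$ with $V_z=E$. By (D1), the corresponding element of $R(\Gamma^\vee)\otimes\CC$ has the same matrix up to signs of entries. It sends $\mathrm{triv}^\vee$ to $\pm E^\vee$, so it equals $\pm E'$. Comparing the two matrices proves (iv).
\end{proof}

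\begin{lemma}\label{lem:inequality}
Let $C$ be a cell meeting $\Pi_{\psi,\xi}$, and put $N_C=\sum_{\pi\in C}m_\psi(\pi)m_\xi(\pi)$. Then $C\subset\Pi_{\psi,\xi}$, and for $\pi\in C$
$$|I_\xi|\,m_\psi(\pi)\leq N_C\,m_\xi(\pi),\qquad |I_\psi|\,m_\xi(\pi)\leq N_C\,m_\psi(\pi).$$
If the first is an equality throughout $C$, then $\chi_\xi$ maps $C$ bijectively to the irreducible representations of $\bK_\xi$ lying over one invariant character of $\bK^1=\ker(\bK_\xi\to\Gamma)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cells}(iii), $m_\xi$ and $m_\psi$ are left and right fixed vectors of $\Omega$. So both are positive on $C$, and $\Omega_{\pi'\pi}=m_\psi(\pi')m_\xi(\pi)/N_C$ there. Pairing the first formula of that lemma with $\chi_\xi(\pi)$ gives
$$\frac{m_\xi(\pi)}{N_C}\sum_{\pi'\in C}m_\psi(\pi')\langle\chi_\xi(\pi'),\chi_\xi(\pi)\rangle
=\frac{\dim\mathrm{End}_{\bK^1}\chi_\xi(\pi)}{|I_\xi|}\leq\frac{m_\xi(\pi)^2}{|I_\xi|}.$$
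The term $\pi'=\pi$ gives the first inequality, and the second is symmetric. Equality forces the $\chi_\xi(\pi)$ to be orthonormal, with $\bK^1$ acting by scalars. By Lemma \ref{lem:cells}(iii), they are then exactly the constituents of $\CC[I_\xi]\otimes\chi_\xi(\pi)$.
\end{proof}

\subsection{A fixed point formula}

Here $\bG$ is semisimple and simply connected. Let it act on $\cB\times\cB$ through $g\mapsto(g,\theta g)$, and let $\tau$ exchange the factors. The $\tau$-stable orbits are indexed by twisted involutions $w$. Let $\mathbb M$ be the rational Grothendieck group of $\widehat\bG$-equivariant complexes, with the relation that changing the sign of $\tau$ changes the sign of the class. The constant sheaves on the orbits give a basis $a_w$. The intersection cohomology complexes give a basis $A_w=\sum_vP^\sigma_{v,w}(1)a_v$, where $P^\sigma_{v,w}$ are the polynomials of \cite{LV}. The trace of $\tau$ on stalks along the diagonal defines a map $\mathbb M\to\mathcal F$, written $a\mapsto a|$. The function $a_w|$ is the indicator of the union of the $\bK$-orbits over $w$.

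For a weight $\mu$ and a virtual $\mathcal D$-module $N$ on $\cB$, let $N(\mu)$ be the Euler characteristic of the cohomology of $N\otimes\mathcal L_{\mu-\rho}$, where $\mathcal L_\nu$ is the line bundle of weight $\nu$. Define $a(\mu)$ in the same way, using $\mathcal L_{\mu-\rho}\boxtimes\mathcal L_{\mu-\rho}$. Converting the second action to a right action by $-\theta$, we regard $a(\mu)$ as a virtual Harish-Chandra bimodule with an involution $\tau$. On associated varieties, $\tau$ acts by $-\theta$.

\begin{proposition}\label{prop:fixed}
Let $a\in\mathbb M$, and let $N$ be a virtual $\bK$-equivariant $\mathcal D$-module with $\eu(N)=a|$. Suppose $a(\mu)$ and $N(\mu)$ are $\cO$-bounded, for some nilpotent orbit $\cO$. Then for $\xi=\bK e\subset\cO\cap\fp$,
$$m_\xi(N(\mu))=\pm\operatorname{tr}(\tau,a(\mu)_e).$$
The sign depends only on $\theta$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the nilpotent cone, and let $H=\prod_iH^{\bK}_{2i}(\mathcal N\cap\fp,\mathbb Q)$ be equivariant Borel-Moore homology. We use the Riemann-Roch map $\RR$ from $\bK$-equivariant coherent sheaves on $\mathcal N\cap\fp$ to $H$, and the Lefschetz-Riemann-Roch map $\RR^\tau$ from $\bK\times\{1,\tau\}$-equivariant coherent sheaves on $\mathcal N$ to $H$. Both come from transformations commuting with proper direct image (\cite{BFQ}, made equivariant as in \cite{EG}). Let $\Delta$ act on $H_{2i}^{\bK}$ by $2^{-i}$. We claim that, without any boundedness assumption,
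\begin{equation}\label{eq:RR}
\RR^\tau[\gr a(\mu)]=\pm\Delta\RR[\gr N(\mu)].
\end{equation}

\emph{Step 1. The right side depends only on $\eu(N)$.} It suffices to show that for the direct image of an equivariant local system $\mathcal V$ on an orbit $Q$, it is independent of $\mathcal V$. Here $\mathcal V$ has rank one and order at most two. Factor $Q\to\cB$ through a smooth equivariant compactification with normal crossing boundary $\bigcup D_i$. Let $\overline{\mathcal V}$ be a Deligne extension with deep poles. It generates a good filtration on the direct image to the compactification. The associated graded is $\overline{\mathcal V}$ tensored with the structure sheaf of the union of the conormal bundles of the strata. So each component of $\RR[\gr N(\mu)]$ is a polynomial, independent of $\mathcal V$, in $c_1(\overline{\mathcal V})\in\sum\mathbb Q[D_i]$. Its value does not change when the poles are deepened, so it is constant.

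\emph{Step 2. The case $a=a_1$.} The conormal bundle of the closed orbit is $T^*\cB$, and $\tau$ acts on it by $(b,n)\mapsto(\theta b,-\theta n)$. The fixed components are the conormal bundles $Z$ of the closed $\bK$-orbits. They are Lagrangian, so their normal bundles are $T^*Z$. Along $Z$, the associated graded sheaf is $\mathcal L_{2\mu}$, and $\tau$ acts on it by a sign. This sign is the same for all $Z$, because the closed orbits have equal dimension. If $x_1,\dots,x_n$ are the Chern roots of $TZ$, then $Z$ contributes to the left side the direct image of
$$\pm e^{2\mu}\prod_j\frac{x_j}{(1-e^{-x_j})(1+e^{x_j})}\cap[Z]=\pm e^{2\mu}\prod_j\frac{x_j}{e^{x_j}-e^{-x_j}}\cap[Z].$$
For $N$, take the sum of the delta modules of the closed orbits, up to sign. After twisting, the associated graded on $Z$ is a line bundle with square $\mathcal L_{2\mu}\otimes\omega_Z$. Its Riemann-Roch class is
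$$e^{\mu}\prod_j\frac{x_j}{e^{x_j/2}-e^{-x_j/2}}\cap[Z].$$
The operator $\Delta$ doubles $\mu$ and the $x_j$ and divides by $2^n$. This gives (\ref{eq:RR}).

\emph{Step 3. The general case.} Let $s$ be a simple reflection. The intertwining functor of \cite{BB} acts on $\eu$ by $-R_s$, and it preserves cohomology when $\mu$ is replaced by $s\mu$. (One uses the $!$ or $*$ version, according to the sign of $\mu$ on the coroot. They induce the same operators here.) Its external square commutes with $\tau$ and has the same property on $\cB\times\cB$. By the Lefschetz formula, the square acts on $a|$ by $-R_s$; the sign comes from exchanging two odd shifts. So the subspace of $\mathbb M$ on which (\ref{eq:RR}) holds for all $\mu$ is stable under these operators. If $sw>w$, the operator sends $a_w$ to $-a_{sw\theta(s)}$ or to $-a_w-2a_{sw}$ \cite{LV}. Hence $a_1$ generates $\mathbb M$, and the claim follows.

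Now let $\dim\cO=2d$. The components of (\ref{eq:RR}) in degree $2d$ are
$$2^{-d}\sum_\xi\operatorname{tr}(\tau,a(\mu)_e)[\overline\xi]=\pm2^{-d}\sum_\xi m_\xi(N(\mu))[\overline\xi].$$
The equivariant homology of each $\bK$-orbit lies in even degrees. So the long exact sequences of the orbit stratification split, and the classes $[\overline\xi]$ are linearly independent.
\end{proof}

\subsection{The cycle of the stable character}

Here $\bG$ is simple and simply connected. The packets of the quasi-split form are nonempty, so $\Gamma^-$ contains an involution. Either $\Gamma$ is $S_3$, $S_4$, or $S_5$; or $|\Gamma|\leq2$; or $\fg$ is classical and $\widehat\Gamma$ is abelian. In each case $\widehat\Gamma\simeq\Gamma\times\mathbb Z/2$. Choose a central involution in $\Gamma^-$ and use it to identify $\Gamma^-$ with $\Gamma$. Do the same for $\Gamma^{\vee-}$.

\begin{proposition}\label{prop:stable}
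There are signs $\epsilon_E$, depending only on $\cO^\vee$ and the inner class, such that
$$m_\xi(\eta_\psi)=\pm\sum_E\epsilon_E\operatorname{tr}(\bar\xi,E)\operatorname{tr}(\bar\psi,E').$$
The sign in front does not depend on $\xi$.
\end{proposition}

\begin{proof}
Choose a linear form $\widetilde\sm$ on functions on $\cB^\vee$ with $\widetilde\sm\circ p^*=\sm_\psi$. Let $N$ be the localization of $[\widetilde\sm]$. By (D1), $N(\lambda)=\eta_\psi$. Let $\kappa(w)$ be $-1$ raised to the rank of $w$ in the poset of twisted involutions. Up to a constant, this rank is the dimension of any $\bK$-orbit over $w$. So (D2) gives $\eu(N)=\pm a|$, where
$$a=\sum_w\kappa(w)\,\widetilde\sm(a_{ww_0}|)\,a_w=\sum_w\kappa(w)\,\widetilde\sm(A_{ww_0}|)\,A_w.$$
The elements indexed by $ww_0$ are formed for $(\bG^\vee,\theta^\vee)$. The second equality is Lusztig's inversion formula \cite[Thm 7.7]{Lu}, which says that $\sum_w\kappa(w)a_w\otimes a_{ww_0}=\sum_w\kappa(w)A_w\otimes A_{ww_0}$.

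If $A_{ww_0}$ is not pulled back from $\cP^\vee\times\cP^\vee$, then $w$ has a descent which fixes $\lambda$, so $A_w(\lambda)=0$. Suppose it is pulled back. Apply Proposition \ref{prop:fixed} to the simply connected cover of $\bG^\vee$, with $\mu=\rho$ and a virtual $\mathcal D$-module pulled back from $\cP^\vee$. We find that $\widetilde\sm(A_{ww_0}|)$ is the trace of $\tau$ on the fiber of $A_{ww_0}(\rho)$ at $e^\vee$, up to a sign depending only on $\psi$. This vanishes unless the fiber is some $E^\vee$. In that case $A_w(\lambda)$ is, up to sign, the bimodule for $I$ with fiber $E$.

So $a(\lambda)$ is $\cO$-bounded, and Proposition \ref{prop:fixed} computes $m_\xi(\eta_\psi)$ as a sum of products of traces. Each $E$ has two extensions to $\widehat\Gamma$, differing by a sign, and likewise for $E^\vee$. Replacing $E^\vee$ by $E'$ changes only the overall sign.

Finally, changing $\theta$ within its inner class replaces $\tau$ by another element of $\widehat\bG\setminus\bG_{\mathrm{ad}}$. The classes $A_w$ are unchanged. The equivariant structure on the line bundle may change by a sign, but this affects all terms equally. The same holds for $\theta^\vee$.
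\end{proof}

Consider the following property of $\cO^\vee$ and the inner class.
\begin{itemize}
\item[(P)] For every real form and all $\psi$ and $\xi$, the parity of $\ell$ is constant on $\Pi_{\psi,\xi}$.
\end{itemize}

\begin{corollary}\label{cor:P}
Property (P) implies Theorems \ref{thm:A} and \ref{thm:C}(i) for this orbit and inner class.
\end{corollary}

\begin{proof}
We first choose the central involutions so that all $\epsilon_E$ are equal. This is clearly possible if $|\Gamma|\leq2$.

If $|\Gamma|>2$, there is a parameter $\psi_0$ with $I_{\psi_0}=\Gamma^\vee$. In the split inner class, let $\psi_0(j)$ act trivially. In the other class of type $D$, all parts of $\cO^\vee$ are odd, and we take a reflection in one factor of the centralizer $\prod O(n_i)$. The remaining case is $D_4(a_1)\subset E_6$. There we take the involution with fixed group $F_4$; the centralizer $S_4$ of $F_4(a_3)$ maps onto $S_3$.

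The constant sheaf on $S_{\psi_0}$ is $P(\pi_0)$ for a representation $\pi_0$ of the quasi-split form, and $m_{\psi_0}(\pi_0)=1$. Choose $\xi_0\subset\AV(\pi_0)$. By (P) and Lemma \ref{lem:inequality},
$$|m_{\xi_0}(\eta_{\psi_0})|\geq|\Gamma|=\sum_E\dim E\dim E'.$$
So in Proposition \ref{prop:stable}, every term has maximal absolute value and all terms have the same sign. Hence $\bar\xi_0$ and $\bar\psi_0$ are central, and with these as base points the $\epsilon_E$ are equal.

By Lemma \ref{lem:cells}(iv), $E\mapsto\operatorname{tr}(\bar\psi,E')$ is evaluation at a conjugacy class $g_\psi$ of $\Gamma$. The same rule defines a bijection on all classes, and it preserves orders of centralizers. By orthogonality of characters,
$$m_\xi(\eta_\psi)=\pm\#\{\gamma\in\Gamma\mid\gamma g_\psi\gamma^{-1}=\bar\xi\},$$
with a sign independent of $\xi$. By (P), there is no cancellation on the left. Every member of $\Pi_\psi$ lies in some $\Pi_{\psi,\xi}$, so all assertions follow.
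\end{proof}

\subsection{Parity}

We continue to assume that $\bG$ is simple and simply connected. For $\xi=\bK e$, let $\mathbf S$ be a maximal torus of $\bK_\xi$ and let $\bL$ be its centralizer in $\bG$. This is the Levi factor of a $\theta$-stable parabolic.

\begin{proposition}\label{prop:swap}
Suppose $e$ is even in $\fl$. Suppose also that Theorem \ref{thm:A}(i) holds, for even dual orbits, for all groups of semisimple rank at most that of $\bL$. Then the parity of $\ell$ is constant on each $\Pi_{\psi,\xi}$.
\end{proposition}

\begin{proof}
Using (D2), regard $\cB$ as a space of Langlands parameters for $\bG^\vee$. Each block of simple $\bK$-equivariant perverse sheaves $F$ corresponds to representations of one real form of $\bG^\vee$. Their functions are $f_F=(-1)^{\dim\operatorname{supp}F}\eu(F)$.

Let $\cB_L$ be a component of $\cB^{\mathbf S}$. The even element $e\in\fl$ defines a projection $p:\cB_L\to\cP_L$ and a linear form $\sm$, as in Section \ref{sec:packets}. Put
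$$\Phi(f)=\sm(p_*(f|_{\cB_L})),\qquad\Phi_w=\Phi\circ C_w.$$
These forms have three properties.

(a) \emph{For fixed $w$, the nonzero numbers $\Phi_w(f_F)$ have one sign on each block.} This follows from (D1) and Lemma \ref{lem:reductions}(i) and (iii).

(b) \emph{If $e\notin\AV(f)$, then $\Phi_w(f)=0$.} The Euler characteristic of the vanishing cycles of $f$, for an $\mathbf S$-invariant test function at a fixed point, can be computed on the fixed locus. So the characteristic variety of $f|_{\cB_L}$ lies in that of $f$. Neither $C_w$ nor $p_*$ enlarges $\AV$.

(c) \emph{$\Phi$ is nonzero on $\varepsilon\mathcal F$.} For the quasi-split form of $\bG^\vee$, the class $[\Phi]$ is parabolically induced. Up to sign, the inducing class is a nonzero representation. On the simply connected cover it is a translate off the wall of a unipotent packet for $\bL e$. So the annihilator of $\pm[\Phi]$ has open orbit $\Ind d(\bL e)=d(\cO)=\cO^\vee$ \cite[Prop A2]{BV}. Its multiplicity polynomial is therefore a nonzero vector of $\sigma\otimes\mathrm{sgn}$. Now use (D1).

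By (b), (c), and (\ref{eq:Rossmann}), $\Phi$ is nonzero on $\sigma_\xi$ and zero on the other summands. For $\pi\in\unip(\cO^\vee)$, let $F_\pi$ be the simple $\mathcal D$-module with $F_\pi(\lambda)=\pi$. These all have the same annihilator. By Section \ref{sec:AC}, the $\sigma_\xi$-component of $\eu(F_\pi)$ is $m_\xi(\pi)v$ for a fixed vector $v\neq0$. Since $\sigma_\xi$ is irreducible and the $C_w$ span $\CC[W]$, we can choose $w$ with $\Phi_w(v)\neq0$. By (b) and Lemma \ref{lem:cells}(i),
$$m_\xi(\pi)\Phi_w(v)=\Phi_w(\varepsilon\eu(F_\pi))=\sum_{\pi'}\Omega_{\pi'\pi}(-1)^{\dim\operatorname{supp}F_{\pi'}}\Phi_w(f_{F_{\pi'}}).$$
The packet $\Pi_\psi$ lies in one block, and on that block $\dim\operatorname{supp}F_\pi+\ell(\pi)$ is constant by (D2). By (a) and Lemma \ref{lem:cells}(ii), the right side is zero or has sign $(-1)^{\ell(\pi)}$ times a constant. On $\Pi_{\psi,\xi}$, the left side is a positive multiple of $\Phi_w(v)$.
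\end{proof}

This gives an inductive step only when $\bL\neq\bG$. The remaining cases need Hodge theory.

\begin{lemma}\label{lem:Hodge}
Let $\bK^\vee_{sc}$ be the fixed group of $\theta^\vee$ in the simply connected cover of $\bG^\vee$. Let $F$ be a simple $\bK^\vee_{sc}$-equivariant $\mathcal D$-module on $\cP^\vee$, with support of dimension $\ell$. If its isotropy representation at $e^\vee$ is irreducible, then the central element $h^\vee(-1)$ acts on $F$ by $(-1)^{\ell-\ell(\psi)}$. This holds for any semisimple $\bG^\vee$.
\end{lemma}

\begin{proof}
The local system defining $F$ has rank one and order at most two, as one sees on $\cB^\vee$. So $F$ underlies a polarizable real Hodge module of weight $\ell$, and its dual is $F(\ell)$. By \cite[Lem 5.1.13]{Sa}, $\gr F$ is Cohen-Macaulay, and its Serre dual is $\gr F(\ell)$ up to a twist independent of $F$.

Near $(p_0,e^\vee)$, the sheaf $\gr F$ is a vector bundle on the conormal bundle of $S_\psi$. Its fiber is the isotropy representation. Let $t\in\CC^\times$ act by $h^\vee(t)$ composed with dilation by $t^{-2}$. This fixes $(p_0,e^\vee)$ and commutes with the reductive centralizer, so it acts on the fiber by a scalar $t^c$. The Tate twist changes this exponent by $\pm2\ell$. So duality gives $c_0-c=c\pm2\ell$, with $c_0$ independent of $F$. Hence the parity of $c-\ell$ is independent of $F$. Now put $t=-1$, and compare with the constant sheaf on $S_\psi$.
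\end{proof}

\begin{proposition}\label{prop:base}
If $\cO$ is distinguished or triangular, then Theorem \ref{thm:A}(i) holds.
\end{proposition}

\begin{proof}
The orbit $\cO$ is even. Let $\mathcal A$ be the quotient of $U(\fg^\vee)$ by the special unipotent ideal of $\cO$. By (Q1), it is a quantization of $\CC[\cO^\vee]$. Since $T^*\cP^\vee$ is a symplectic resolution, every such quantization is the algebra of global sections of a sheaf $\mathcal D'$ of twisted differential operators on $\cP^\vee$ \cite[Thm 3.4]{Lo22}. The infinitesimal character is integral, so the twist is by a line bundle $\mathcal L$.

Let $\pi\in\Pi_\psi$. Choose a simple $\bK^\vee_{sc}$-constituent $F$ of $P(\pi)$ with $\sm_\psi(\eu F)\neq0$, and put $X=\Gamma(F\otimes\mathcal L)$. If $X_0\subset X$ is a nonzero submodule, then $\mathcal D'\otimes_{\mathcal A}X_0$ maps onto $F\otimes\mathcal L$. The moment map is an isomorphism over $\cO^\vee$, so $X_0$ has the same multiplicities as $X$. Since $\mathcal A$ is simple, $X_0=X$.

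Thus $X$ is irreducible and special unipotent. By (Q3), applied to $\bG^\vee$, its isotropy representation is irreducible. That of $F$ differs from it by a character. Since $h^\vee(-1)$ acts on all $P(\pi)$ by the same scalar, Lemma \ref{lem:Hodge} completes the proof.
\end{proof}

\begin{lemma}\label{lem:even}
Suppose $\Psi$ contains an elliptic parameter. Then for every real form in the inner class and every $\xi$, the element $e$ is even in $\fl$. If $\bL=\bG$, then $\cO$ is distinguished or triangular.
\end{lemma}

\begin{proof}
By maximality of $\mathbf S$, the involution $\theta$ acts by $-1$ on the reductive centralizer of $e$ in $[\fl,\fl]$. On two simple factors exchanged by $\theta$, this makes $e$ distinguished, hence even. Suppose $e$ is not even in some $\theta$-stable factor. We apply Lemma \ref{lem:toral}.

If the factor has type $E_7$ or $E_8$, then $\cO$ is $A_4+A_1$, $D_7(a_2)$, or $E_6(a_1)+A_1$. So $\cO^\vee=d(\cO)$ is one of $A_4+A_1$, $E_6(a_1)+A_1$, and $A_4+2A_1$. None of these is even.

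Otherwise the factor has type $A$ or $E_6$, and $\theta$ is outer on it. Then $\theta$ is outer on $\fg$. If $\fg$ has type $D$, the factor is $D_3$, whose toral orbits are even. If $\fg$ has type $A$ or $E_6$, then $\theta^\vee$ is inner, so $\cO^\vee$ is distinguished. Hence $\cO=\{0\}$ in type $A$, and $\cO$ is $\{0\}$, $A_1$, or $A_2$ in $E_6$. The candidates for $e$ in $E_6$ are the partition $(3,2,1)$ in $A_5$ and the two orbits of Lemma \ref{lem:toral}(i). None of them lies in these orbits.

If $\bL=\bG$, then $\cO$ and $\cO^\vee$ are both even and toral. The case $D_4(a_1)\subset E_6$ is excluded because one of $\theta$ and $\theta^\vee$ is inner.
\end{proof}

\subsection{Main results in the even case}

\begin{proof}[Proof of Theorem \ref{thm:A} for even $\cO^\vee$, and of Theorem \ref{thm:C}]
We prove Theorem \ref{thm:A}(i) by induction on the semisimple rank. By Lemma \ref{lem:reductions}(ii), we may assume that $\bG$ is simply connected and that $G$ has simple Lie algebra.

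If $G$ is a complex group, then $\Pi_\psi$ is the set of simple bimodules for $I$. This is a single cell, so Lemma \ref{lem:cells}(ii) applies. Now let $\fg$ be simple. If $\psi$ is not elliptic, use Lemma \ref{lem:reductions}(i) and the induction hypothesis. If $\psi$ is elliptic, Lemma \ref{lem:even} and Propositions \ref{prop:swap} and \ref{prop:base} give (P), and Corollary \ref{cor:P} applies. This completes the induction.

Property (P) now holds for every even orbit. So Corollary \ref{cor:P} gives Theorems \ref{thm:A}(ii) and \ref{thm:C}(i) when $\bG$ is simple and simply connected. For a simple complex group there is one $\xi$ and one $\psi$. The sum in question is $\sum\dim E\dim E^\vee$, the order of Lusztig's quotient of one factor of $\fg$, and this is $|Z_\Gamma(\bar\xi)|$. The general case follows by restricting to $G_{sc}$ and taking products.

Finally, let $\xi$ and $\psi$ be full, and let $C\subset\Pi_{\psi,\xi}$ be a cell. Multiplying the inequalities of Lemma \ref{lem:inequality} gives $N_C\geq|Z_\Gamma(\bar\xi)|$. By Theorem \ref{thm:C}(i), $C=\Pi_{\psi,\xi}$ and both inequalities are equalities. This proves Theorem \ref{thm:C}(ii).
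\end{proof}

\section{Arbitrary Dual Orbits}

\subsection{Elliptic parameters}

Identities like (\ref{eq:cohind}) below are established in much greater generality by Adams, Ionov, Mason-Brown, and Vogan \cite{AIMV}, who also pass through the good range. We include a proof of the case we need.

\begin{proposition}\label{prop:elliptic}
Theorem \ref{thm:A} holds if $\psi$ is elliptic.
\end{proposition}

\begin{proof}
We may assume that $\bG$ is simply connected, that $G$ has simple Lie algebra, and that $\cO^\vee$ is not even. Since $\psi(j)$ acts by $-1$ on the centralizer of the triple, $\fg$ is simple and $\cO^\vee$ is toral. In type $A$, the involution $\psi(j)$ would be outer, so $\psi(SL_2)$ would preserve a symmetric or skew form. Its distinct parts would then have the same parity, a contradiction. So $\cO^\vee$ is one of the five orbits of Lemma \ref{lem:toral}(i). In each case $\mathbf H^\vee$ is connected.

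Let $\nu$ be a generic cocharacter of the torus centralizing $\psi(SL_2)$. It defines a parabolic $\bL^\vee\mathbf U^\vee$ of $\mathbf H^\vee$, which $y$ takes to its opposite. The parameter $\psi$ factors through a parameter $\psi_L$ for $\langle\bL^\vee,y\rangle$. The orbit of $\psi_L$ is distinguished, and in the five cases its component group in the adjoint group of $\bL^\vee$ is trivial. So Corollary \ref{cor:B} is already known for $\psi_L$.

Let $\fq=\fl+\mathfrak u$ run over the $\bK$-classes of $\theta$-stable parabolic subalgebras of the type defined by $\nu$. Write $\eta_\fq$ for the stable character of $\psi_L$ on the $\rho(\mathfrak u)$-cover of the real Levi subgroup. Let $\mathcal R_\fq$ be the Euler characteristic of cohomological induction, normalized to preserve infinitesimal character and to be positive in the good range.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:cohind}
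\eta_\psi=\sum_\fq\mathcal R_\fq\eta_\fq.
\end{equation}
For $x\in\cP^\vee_L$, let $\mathsf Jf(x)$ be the Euler integral of $f$ over $\mathbf U^\vee x$. Let $S\subset\cP^\vee_L$ be an orbit. At infinitesimal character $\lambda+n\nu$ with $n\gg0$, the sum $\sum_\fq\mathcal R_\fq\St(S)$ is the stable standard representation of $G$ with the same Langlands parameter. By (D1), continuing it back to $\lambda$ applies an operator $R_w$. Its Schubert cell maps onto $\mathbf U^\vee x$ with affine spaces as fibers. So the right side of (\ref{eq:cohind}) is $[\sm_{\psi_L}\circ\mathsf J]$.

On full flag varieties, $\mathsf J$ is $R_w$ followed by restriction to the Borel subalgebras contained in $\fl^\vee+\mathfrak u^\vee$. This subvariety is transverse to the $\bK^\vee$-orbits, and their conormal vectors along it lie in $\fl^\vee$. So $\sm_{\psi_L}(\mathsf Jf)=0$ whenever $e^\vee\notin\AV(f)$. It follows that $\sm_{\psi_L}\circ\mathsf J$ is a multiple of $\sm_\psi$.

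The points of $S_\psi$ are fixed by $y$. If such a point is attracted to $\cP^\vee_L$ by $\nu$, it is also attracted to $\cP^\vee_L$ by $-\nu$, so it lies in $\cP^\vee_L$. Thus $\mathsf J1_{S_\psi}$ is the indicator of $S_\psi\cap\cP_L^\vee$, a union of closed orbits which includes $S_{\psi_L}$. So the multiple is $1$.

\emph{Step 2.} Each $\eta_\fq$ is a representation up to sign. We show that the sign is independent of $\fq$. Let $\pi_L$ be a constituent, so that $m_{\psi_L}(\pi_L)=1$. Its perverse sheaf is the restriction to a transverse slice of $P(\pi)$, where $\pi$ is induced from $\pi_L$ at $\lambda+n\nu$. By Lemma \ref{lem:Hodge}, the sign is the scalar by which $h^\vee(-1)$ acts on $P(\pi)$. Here we work in the simply connected cover of $\bG^\vee$, where $h^\vee(-1)$ differs from the square of a lift of $y$ by a fixed central element.

If $y$ normalizes a maximal torus $\mathbf T$, Tits' formula for the square of a Weyl group representative gives $y^2\in e^{2\pi i\rho}(\mathbf T^y)^0$. So in every stabilizer on the flag variety, $h^\vee(-1)$ lies in the same component as one fixed central element. It therefore acts on all $P(\pi)$ by the same scalar.

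Each $\pi_L$ is weakly unipotent \cite[Prop 5.10]{BV} and lies in the weakly fair range. So $\mathcal R_\fq\pi_L$ is a representation or zero \cite[Ch XII]{KV}. With (\ref{eq:cohind}), this proves Theorem \ref{thm:A}(i).

\emph{Step 3.} The class $[\gr\mathcal R_\fq\pi_L]$ is the direct image from $\bK\times^{\mathbf Q\cap\bK}(\AV(\pi_L)+\mathfrak u\cap\fp)$ of the pullback of $[\gr\pi_L]$, twisted by a line bundle. Indeed, the two classes have the same $\bK$-types by Blattner's formula, and $\bK$-types determine such a class \cite{AV}. By Corollary \ref{cor:B} for $\psi_L$, it follows that $|m_\xi(\eta_\psi)|$ counts the $\theta$-stable parabolics of the given type with $e\in\cO_L+\mathfrak u$. By (Q1), these are the fixed points above $e$ of the lift $g_\psi(\fq,n)=(\theta\fq,-\theta n)$.
\end{proof}

\subsection{Real points and parabolic induction}\label{sec:real}

Let $\mathsf X$ be the variety of homomorphisms $\phi:\mathfrak{sl}_2\to\fg$ of type $\cO$. Evaluation at any nonzero nilpotent element of $\mathfrak{sl}_2$ is a homotopy equivalence $\mathsf X\to\cO$. The Cartan involutions of $\mathfrak{sl}_2(\mathbb R)$ and $G$ define an involution of $\mathsf X$, which a suitable evaluation carries to $-\theta$. Their complex conjugations define a second involution, which another evaluation carries to complex conjugation. The two involutions agree on the homomorphisms compatible with the compact forms, and these form a deformation retract of $\mathsf X$.

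So lifts of $-\theta$ to a cover of $\cO$ correspond to lifts of complex conjugation. Corresponding lifts have equally many fixed points above elements related by the Kostant-Sekiguchi correspondence. That correspondence also takes associated cycles to wave front cycles \cite{SV}. Theorem \ref{thm:A}(ii) therefore says that the wave front cycle of $\sum m_\psi(\pi)\pi$ counts real points in the fibers of $\widetilde\cO$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $\mathbf M^L$ so that $\psi$ factors through an elliptic parameter $\psi_M$. Suppose first that $G$ has a corresponding real parabolic $P=MN$. Then $\eta_\psi=\Ind_M^G\eta_{\psi_M}$, and (i) follows from Proposition \ref{prop:elliptic}.

The same proposition gives a lift of complex conjugation to $\widetilde\cO_M$. It induces a lift on $\bG\times^{\mathbf P}(\widetilde\cO_M\times\mathfrak n)$, and hence, by (Q1), on $\widetilde\cO$. Let $x\in\cO$ be real. Barbasch's formula \cite[Sec 5]{Ba} expresses the wave front multiplicity of an induced representation at $x$ as a sum over the real conjugates of $P$ whose Lie algebra contains $x$ with Levi component in $\cO_M$. Each term is the multiplicity of the inducing representation at that component. By Proposition \ref{prop:elliptic}, this sum is the number of real points of $\widetilde\cO$ above $x$.

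If $G$ has no such parabolic, then $\eta_\psi=0$. Take the lift constructed for the quasi-split form and twist it by an element of $\bG$ defining the inner form $G$. It lies over complex conjugation on $\bG/\mathbf P$, which has no fixed points. So both sides of (ii) vanish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABV} J.~Adams, D.~Barbasch, and D.~Vogan. \emph{The Langlands Classification and Irreducible Characters for Real Reductive Groups}. Birkh\"auser, 1992.

\bibitem{AdC} J.~Adams and F.~du Cloux. Algorithms for representation theory of real reductive groups. \emph{J. Inst. Math. Jussieu} 8, 2009.

\bibitem{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown, and D.~Vogan. The unitarity of Arthur packets for real reductive groups. arXiv:2606.01609.

\bibitem{AV} J.~Adams and D.~Vogan. Associated varieties for real reductive groups. \emph{Pure Appl. Math. Q.} 17, 2021.

\bibitem{Ba} D.~Barbasch. Orbital integrals of nilpotent orbits. \emph{Proc. Sympos. Pure Math.} 68, 2000.

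\bibitem{BMSZ} D.~Barbasch, J.-J.~Ma, B.~Sun, and C.-B.~Zhu. Special unipotent representations of real classical groups: counting and reduction; construction and unitarity. arXiv:2205.05266 and arXiv:1712.05552.

\bibitem{BT} D.~Barbasch and P.~Trapa. Stable combinations of special unipotent representations. arXiv:1010.6297.

\bibitem{BV} D.~Barbasch and D.~Vogan. Unipotent representations of complex semisimple groups. \emph{Ann. of Math.} 121, 1985.

\bibitem{BFQ} P.~Baum, W.~Fulton, and G.~Quart. Lefschetz-Riemann-Roch for singular varieties. \emph{Acta Math.} 143, 1979.

\bibitem{BB} A.~Beilinson and J.~Bernstein. A generalization of Casselman's submodule theorem. \emph{Progr. Math.} 40, 1983.

\bibitem{Ca} R.~Carter. \emph{Finite Groups of Lie Type}. Wiley, 1985.

\bibitem{Ch} J.-T.~Chang. Asymptotics and characteristic cycles for representations of complex groups. \emph{Compositio Math.} 88, 1993.

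\bibitem{Cl} L.~Clozel. Changement de base pour les repr\'esentations temp\'er\'ees des groupes r\'eductifs r\'eels. \emph{Ann. Sci. \'Ec. Norm. Sup.} 15, 1982.

\bibitem{EG} D.~Edidin and W.~Graham. Riemann-Roch for equivariant Chow groups. \emph{Duke Math. J.} 102, 2000.

\bibitem{KV} A.~Knapp and D.~Vogan. \emph{Cohomological Induction and Unitary Representations}. Princeton, 1995.

\bibitem{Ko} R.~Kottwitz. Stable nilpotent orbital integrals on real reductive Lie algebras. \emph{Represent. Theory} 4, 2000.

\bibitem{Lo11} I.~Losev. Finite-dimensional representations of $W$-algebras. \emph{Duke Math. J.} 159, 2011.

\bibitem{Lo22} I.~Losev. Deformations of symplectic singularities and orbit method for semisimple Lie algebras. \emph{Selecta Math.} 28, 2022.

\bibitem{LMBM} I.~Losev, L.~Mason-Brown, and D.~Matvieievskyi. Unipotent ideals and Harish-Chandra bimodules. arXiv:2108.03453.

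\bibitem{LO} I.~Losev and V.~Ostrik. Classification of finite-dimensional irreducible modules over $W$-algebras. \emph{Compositio Math.} 150, 2014.

\bibitem{Lu} G.~Lusztig. A bar operator for involutions in a Coxeter group. \emph{Bull. Inst. Math. Acad. Sin.} 7, 2012.

\bibitem{LV} G.~Lusztig and D.~Vogan. Hecke algebras and involutions in Weyl groups. \emph{Bull. Inst. Math. Acad. Sin.} 7, 2012.

\bibitem{MB} L.~Mason-Brown. Unipotent representations attached to the principal nilpotent orbit. arXiv preprint, 2019.

\bibitem{MMY} L.~Mason-Brown, D.~Matvieievskyi, and S.~Yu. Unipotent representations of complex groups and extended Sommers duality. arXiv:2309.14853.

\bibitem{Ro} W.~Rossmann. Nilpotent orbital integrals in a real semisimple Lie algebra and representations of Weyl groups. \emph{Progr. Math.} 92, 1990.

\bibitem{Sa} M.~Saito. Modules de Hodge polarisables. \emph{Publ. RIMS} 24, 1988.

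\bibitem{SV} W.~Schmid and K.~Vilonen. Characteristic cycles and wave front cycles of representations of reductive Lie groups. \emph{Ann. of Math.} 151, 2000.

\bibitem{Sh} D.~Shelstad. Tempered endoscopy for real groups III. \emph{Represent. Theory} 12, 2008.

\bibitem{V82} D.~Vogan. Irreducible characters of semisimple Lie groups IV. \emph{Duke Math. J.} 49, 1982.

\bibitem{V91} D.~Vogan. Associated varieties and unipotent representations. \emph{Progr. Math.} 101, 1991.

\bibitem{Yu} S.~Yu. Special unipotent representations and the coadjoint orbit method. arXiv:2607.20144.

\end{thebibliography}

\end{document}
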